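\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
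\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Rational models of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Biswas and Huisman, a closed surface has at most one rational
real algebraic model up to birational diffeomorphism. We show that uniqueness
fails in every dimension $n\ge3$, and that it fails for the sphere $\Sph^n$
itself whenever $n\ge5$ and neither $n+1$ nor $n+2$ is a power of $2$. In these
dimensions we construct continuum many rational models of $\Sph^n$, given by
explicit quartic equations, such that every regular map between two distinct
ones is null-homotopic. For odd $n$ they are not even birationally homeomorphic.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By the work of Nash and Tognoli, every closed connected smooth manifold $M$ is
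diffeomorphic to the real locus $X(\R)$ of a smooth projective variety $X$
defined over $\R$. We call $X$ a \emph{model} of $M$, and a \emph{rational model}
if it is birational over $\R$ to a projective space. Models are compared by means
of \emph{birational diffeomorphisms}, that is, birational maps which, together
with their inverses, are defined at all real points. Up to this equivalence, a
closed manifold of positive dimension always has uncountably many models
\cite{BK91}. Rational models are much scarcer. The circle has only $\PP^1_\R$,
and Biswas and Huisman, answering a question of Mangolte, proved that uniqueness
persists for surfaces:

\begin{theorem*}[{\cite[Theorem 1.2]{BH}}]
Two rational models of the same closed connected surface are birationally
diffeomorphic.
\end{theorem*}

In higher dimension one can blow up curves of positive genus, so one expects
several rational models for manifolds with enough homology. The real test is the
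sphere $\Sph^n$, whose standard model is the quadric
$Q_n=\{x_0^2=x_1^2+\dots+x_{n+1}^2\}$. Blowing up a smooth centre with real
points destroys its topology, and blowing up a centre without real points gives
an equivalent model. Other rational varieties with a sphere as real locus do
occur, for instance among the four-dimensional intersections of two quadrics
studied in \cite{HKT}. To our knowledge, however, no rational model of a sphere
has been shown to be inequivalent to $Q_n$.

Call an integer $n$ \emph{admissible} if $n\ge5$ and neither $n+1$ nor $n+2$ is
a power of $2$. The admissible integers are $5,8,9,\dots,13,16,\dots,29,32,\dots$

\begin{theorem}\label{thm:first}
Up to birational diffeomorphism, each of the following manifolds has continuum
many rational models:
\begin{enumerate}
\item[\rm(1)] the sphere $\Sph^n$ for every admissible $n$, and its product with
any closed manifold that has a rational model;
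\item[\rm(2)] the manifold
$\bigl((\Sph^1\times\Sph^2)\,\#\,(\Sph^1\times\Sph^2)\bigr)\times(\Sph^1)^{n-3}$
for every $n\ge3$.
\end{enumerate}
In particular, rational models of closed $n$-manifolds are always unique if and
only if $n\le2$.
\end{theorem}

Part (2) is elementary, and the substance of the theorem is part (1). Our spheres
are deformations of the round one. The simplest is
\begin{equation}\label{eq:five}
y_1^2+y_2^2+y_3^2+(x_1^2+x_2^2+x_3^2)+t^2(x_1^2+x_2^2+x_3^2)^2=x_1,
\tag{$*$}
\end{equation}
which bounds a convex body in $\R^6$. For $t>0$ the periods of its real locus
are those of an elliptic curve, and yet the variety remains rational over $\R$.
The parametrisation comes from the multiplication of quaternions, and in general
from Pfister's theorem on sums of $2^a$ squares. This is where the condition on
$n$ enters. In spirit it is close to the rationality constructions for forms of
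linear sections of $\mathrm{Gr}(2,6)$ given by Kuznetsov and Prokhorov \cite{KP}.

To tell the models apart we use the Hodge structure generated by the homology of
$X(\R)$ inside that of $X(\C)$ (Definition~\ref{def:V}). It refines the kernel of
$H_*(X(\R))\to H_*(X(\C))$, whose invariance is due to Bochnak--Kucharz
\cite{BK01} and Ozan \cite{Oz}; see \cite{Ba} for a recent extension to other
cohomology theories. In odd dimension we also use a motivic measure with values
in $\Z/2$ that vanishes on varieties without real points. These invariants give
more than Theorem~\ref{thm:first} asserts.

\begin{theorem}\label{thm:second}
Let $n$ be admissible. There are rational models $X_t$ of $\Sph^n$, indexed by
$t>0$ and birationally diffeomorphic to quartic hypersurfaces of $\A^{n+1}_\R$,
and a set $J\subseteq\R_{>0}$ of the cardinality of the continuum, with the
following properties.
\begin{enumerate}
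\item[\rm(1)] Every regular map $Q_n(\R)\to X_t(\R)$, $t>0$, is null-homotopic.
So is every regular map $X_{t'}(\R)\to X_t(\R)$ for distinct $t,t'\in J$.
\item[\rm(2)] If $n$ is odd, no two of the varieties $Q_n$ and $X_t$, $t\in J$,
are birationally homeomorphic. Their real loci are not even piecewise isomorphic.
\end{enumerate}
\end{theorem}

Our construction does not reach the remaining spheres. For $n=3$ the analogue of
\eqref{eq:five}, with a single variable $x$, is birational to one of the
threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Th\'el\`ene and Pirutka \cite{CTP}.
Benoist and Pirutka \cite{BP} showed that these admit no uniform rationality
construction. We therefore leave open:

\begin{question*}
Is $Q_n$ the only rational model of $\Sph^n$ when $n=3$, $n=4$, or
$n\in\{2^a-2,\,2^a-1\}$ with $a\ge3$?
\end{question*}

Section~\ref{sec:prelim} gathers preliminary material. In
Section~\ref{sec:hodge} we define the Hodge structure of the real locus, explain
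how to compute it in the presence of a circle action, and prove
Theorem~\ref{thm:first}(2). The spheres of odd and of even dimension are
constructed in Sections~\ref{sec:odd} and~\ref{sec:even}, and
Theorems~\ref{thm:first}(1) and~\ref{thm:second}(1) are deduced in
\S\ref{sec:proofs}. Section~\ref{sec:homeo} deals with birational homeomorphisms.

\section{Preliminaries}\label{sec:prelim}

A \emph{real variety} is a geometrically integral quasi-projective scheme over
$\R$, and \emph{rational} means rational over $\R$. We write $\langle\,,\rangle$
for the standard bilinear form on $K^N$, for any field $K$, and
$|x|^2=\langle x,x\rangle$. The standard basis is $e_1,\dots,e_N$. If $x\in K^s$
and $s\le N$, then $\tilde x$ is the vector $(x,0)\in K^N$. The cardinality of
the continuum is $\mathfrak c$.

\subsection{Models and regular maps}

A \emph{regular map} $X(\R)\to Y(\R)$ between the real loci of smooth real
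varieties is a map induced by a rational map $X\dashrightarrow Y$ that is defined
at every real point.

\begin{lemma}\label{lem:completion}
Let $X$ be a smooth projective scheme over $\R$ and $U\subseteq X$ a dense open
subset such that $U(\R)$ is compact, possibly empty. Then $X(\R)=U(\R)$.
\end{lemma}

\begin{proof}
The set $X(\R)\setminus U(\R)$ is open in $X(\R)$ for the Euclidean topology, and
is contained in a nowhere dense Zariski closed subset of $X$. It is therefore
empty, by the implicit function theorem.
\end{proof}

Let $W$ be a real variety whose real locus is compact and contained in the smooth
locus $W^{\rm sm}$. We denote by $\overline W$ any smooth projective completion
of $W^{\rm sm}$. One exists by Hironaka's theorem, and $\overline W(\R)=W(\R)$ by
Lemma~\ref{lem:completion}.

\subsection{Similitudes and a criterion for rationality}

\begin{lemma}\label{lem:pfister}
Let $r$ be a power of $2$, let $s\le r$, and let $N$ be a positive multiple of
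$r$. Put $L=\R(x_1,\dots,x_s)$ and $q=|x|^2\in L$. Suppose that
$a_1,\dots,a_p,b_1,\dots,b_p\in L^N$ satisfy
$\langle b_i,b_j\rangle=q\langle a_i,a_j\rangle$ for all $i,j$. Then there is
$T\in\mathrm{GL}_N(L)$ such that $Ta_i=b_i$ for all $i$ and
$\langle Tu,Tu'\rangle=q\langle u,u'\rangle$ for all $u,u'\in L^N$.
\end{lemma}

\begin{proof}
By Pfister's theorem, every nonzero sum of $r$ squares is a similarity factor of
the standard form on $L^r$ \cite[Theorem X.1.8]{Lam}. Hence there is a similitude
$T_0$ of $L^N$ of ratio $q$. The standard form on $L^N$ is anisotropic, so
$T_0a_i\mapsto b_i$ is a well-defined isometry between two non-degenerate
subspaces. By Witt's theorem it extends to an isometry of $L^N$, which we compose
with $T_0$.
\end{proof}

Such a similitude $T$ defines a birational transformation of $\A^s\times\A^N$,
\begin{equation}\label{eq:Phi}
\Phi\colon(x,Y)\longmapsto(\mu,v)=\bigl(x/q,\;TY/q\bigr),
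\end{equation}
which is an isomorphism over a dense open subset of $\A^s$. It satisfies
\begin{equation}\label{eq:rules}
|Y|^2=q\,|v|^2,\qquad \langle Y,a_i\rangle=\langle v,b_i\rangle .
\end{equation}

\begin{lemma}\label{lem:rational}
Let $W\subseteq\A^s\times\A^N$ be a real variety that dominates $\A^s$. Suppose
that, over a dense open subset of $\A^s$, the map $\Phi$ identifies $W$ with the
zero locus $W'$ of real polynomials $g_1,\dots,g_m$ in $(\mu,v)$ which have
degree at most $1$ in $\mu$. If the Jacobian matrices $\partial g/\partial\mu$
and $\partial g/\partial v$ both have rank $m$ at some real point of $W'$, then
$W$ is rational.
\end{lemma}

\begin{proof}
Both projections of $W'$ are smooth at this point, so the irreducible component
$W_0$ of $W'$ through it dominates both $\A^s$ and $\A^N$. As it dominates
$\A^s$, it is birational to $W$. As it dominates $\A^N$, its generic fibre over
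$\A^N$ is a component of that of $W'$, which is an affine subspace of
$\A^s_{\R(v)}$. So $W_0$ is rational.
\end{proof}

\subsection{Hodge structures}

Except in Section~\ref{sec:homeo}, Hodge structures are rational, pure and
polarisable, and so they are semisimple. We do not distinguish a Hodge structure
from its Tate twists. A \emph{factor} is an isomorphism class of simple direct
summands. The next lemma is L\'az\'ar's argument on free sets \cite{Laz}.

\begin{lemma}\label{lem:free}
Let $I\subseteq\R$. For each $t\in I$ let $V_t$ be a Hodge structure and $T_t$ a
factor of $V_t$. If the $T_t$ form $\mathfrak c$ isomorphism classes, there is
$J\subseteq I$ of cardinality $\mathfrak c$ such that $T_t$ is not a factor of
$V_{t'}$ for any distinct $t,t'\in J$.
\end{lemma}

\begin{proof}
We may assume that the $T_t$ are pairwise non-isomorphic. For each $t'\in I$
there are only finitely many $t\neq t'$ such that $T_t$ is a factor of $V_{t'}$.
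Choose an interval with rational endpoints that contains $t'$ and none of them.
By K\"onig's theorem, $\mathfrak c$ is not a countable sum of smaller cardinals,
so some interval is chosen by $\mathfrak c$ values of $t'$. These values form the
set $J$.
\end{proof}

\section{The Hodge structure of the real locus}\label{sec:hodge}

\subsection{Definition and basic properties}

\begin{definition}\label{def:V}
Let $X$ be a smooth projective real variety. We denote by $\V_k(X)$ the smallest
sub-Hodge structure of $H_k(X(\C),\Q)$ containing the image of $H_k(X(\R),\Q)$.
\end{definition}

We shall use repeatedly that a morphism of Hodge structures maps the sub-Hodge
structure generated by a set onto the one generated by the image of that set.

\begin{proposition}\label{prop:functorial}
Let $X$ and $Y$ be smooth projective real varieties. If some regular map
$\varphi\colon X(\R)\to Y(\R)$ induces a surjection
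$H_k(X(\R),\Q)\to H_k(Y(\R),\Q)$, then $\V_k(Y)$ is a quotient of $\V_k(X)$.
\end{proposition}

\begin{proof}
Let $U\subseteq X$ be the domain of definition of $\varphi$. Choose a smooth
projective real variety $Z$ and a birational morphism $\pi\colon Z\to X$, which
is an isomorphism over $U$, such that $\psi=\varphi\circ\pi$ is a morphism. Then
$\pi$ identifies $Z(\R)$ with $X(\R)$. The Gysin map
$\pi^!\colon H_k(X(\C),\Q)\to H_k(Z(\C),\Q)$ is a morphism of Hodge structures.
It sends the class of a cycle in $U(\C)$ to the class of its lift, because the
Poincar\'e dual of such a cycle comes from the compactly supported cohomology of
$U(\C)$. Therefore $\psi_*\pi^!$ maps the image of $H_k(X(\R),\Q)$ onto the image
of $H_k(Y(\R),\Q)$, and so maps $\V_k(X)$ onto $\V_k(Y)$.
\end{proof}

\begin{corollary}\label{cor:count}
The Hodge structures $\V_k(X)$ are invariant under birational diffeomorphisms.
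Suppose that, as $X$ runs over a family of smooth projective real varieties, the
$\V_k(X)$ have altogether $\mathfrak c$ factors. Then for every smooth projective
real variety $Y$ with $Y(\R)\ne\emptyset$, the products $X\times Y$ fall into
$\mathfrak c$ classes up to birational diffeomorphism.
\end{corollary}

\begin{proof}
Two Hodge structures that are quotients of each other are isomorphic, which gives
the first assertion. Proposition~\ref{prop:functorial}, applied to the
projection, shows that every factor of $\V_k(X)$ is a factor of
$\V_k(X\times Y)$. Each $\V_k(X\times Y)$ has finitely many factors, so there are
at least $\mathfrak c$ classes. There are only $\mathfrak c$ real varieties.
\end{proof}

The following result allows us to discard variables in pairs.

\begin{proposition}\label{prop:reduction}
Let $B$ be a smooth affine real variety with orientable real locus. Let $f(b,w)$
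be a regular function on $B\times\A^{2c}$, invariant under the scalar action of
the unit circle on $w\in\R^{2c}=\C^c$. Assume that
\[
W=\{f=0\}\subseteq B\times\A^{2c}\qquad\text{and}\qquad
F=\{f(b,0)=0\}\subseteq B
\]
are real varieties, that $W(\R)$ is compact, that $df$ does not vanish on
$W(\R)$, and that $F(\R)$ is non-empty and connected. Put $d=\dim F$. Then every
factor of $\V_d(\overline F)$ is a factor of $\V_{d+2c}(\overline W)$.
\end{proposition}

\begin{proof}
Put $\zeta_j=w_{2j-1}+\sqrt{-1}\,w_{2j}$ and
$\zeta'_j=w_{2j-1}-\sqrt{-1}\,w_{2j}$. By invariance, $f$ is a polynomial in the
products $\zeta_j\zeta'_k$ with coefficients in $\C[B]$. In particular
$\partial f/\partial w=0$ along $w=0$. So $F(\R)$, like $W(\R)$, is a compact
regular level set, and both manifolds are orientable.

The complex subvariety $Z_0=\{\zeta_1=\dots=\zeta_c=0\}$ of $W_\C$ is isomorphic
to $F_\C\times\A^c$, and it meets $W(\R)$ exactly along $F(\R)$. This
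intersection is transverse in $W(\C)$. Indeed, at a point of $F(\R)$ the tangent
space of $W(\R)$ contains $\R^{2c}$, which $d\zeta$ maps onto $\C^c$.

The open subset $Z_1=F_\C^{\rm sm}\times\A^c$ of $Z_0$ lies in $W_\C^{\rm sm}$
and contains $F(\R)$. Choose a smooth projective completion $Z$ of $Z_1$ on which
the inclusion and the projection extend to morphisms
$\iota\colon Z\to\overline W_\C$ and $\pi\colon Z\to\overline F_\C$. The image of
$Z\setminus Z_1$ lies in the complement of $Z_1$ in its closure, which does not
meet $W(\R)$. Hence $\iota$ is transverse to $W(\R)$, with preimage $F(\R)$, and
\[
\pi_*\iota^![W(\R)]=\pm[F(\R)]\quad\text{in }H_d(\overline F(\C),\Q).
\]
The map $\pi_*\iota^!$ is a morphism of Hodge structures, and $[F(\R)]$ generates
$\V_d(\overline F)$. The result follows.
\end{proof}

\subsection{Examples}\label{sec:examples}

\subsubsection{Quadrics and curves of genus one}\label{sec:basic}

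The cohomology of a smooth quadric is spanned by algebraic classes. So the only
possible factor of $\V_n(Q_n)$ is the trivial Hodge structure $\Q$.

Let $E$ be a smooth projective real curve of genus one with
$E(\R)\neq\emptyset$. A nonzero real holomorphic $1$-form on $E$ restricts to a
volume form on each component of $E(\R)$, so $\V_1(E)\ne0$. Since $H_1(E(\C),\Q)$
is simple, it is equal to $\V_1(E)$. This Hodge structure determines $E_\C$ up to
isogeny, and isogeny classes are countable.

\subsubsection{A family of rational threefolds}

\begin{proof}[Proof of Theorem~\ref{thm:first}\,{\rm(2)}]
Let $B=\Sph^1\times\Sph^1$ be the product of two affine unit circles, whose real
points we view as pairs $(\alpha,\beta)$ of complex numbers of modulus $1$. For
$0<t<2$ let $W_t\subseteq B\times\A^2$ be given by
\[
|\xi|^2=t+\re\alpha+\re\beta,\qquad \xi\in\R^2=\C .
\]
The right-hand side vanishes transversally along a circle and is negative on an
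open disc of the torus. Let $\Sigma$ be the complement of this disc. Then
$W_t(\R)$ is the boundary of $\Sigma\times D^2$, which is
$(\Sph^1\times\Sph^2)\#(\Sph^1\times\Sph^2)$.

Put $\beta=(1+\sqrt{-1}\,\tau)/(1-\sqrt{-1}\,\tau)$ and
$\eta=(1+\sqrt{-1}\,\tau)\xi$. The equation becomes
\[
|\eta|^2=(t+1+\re\alpha)+(t-1+\re\alpha)\tau^2 .
\]
This is a smooth quadric surface over the function field of the first circle. It
has the rational point $\tau=0$, $\eta=a+b\alpha$, where $a,b\in\R$ satisfy
$a^2+b^2=t+1$ and $2ab=1$. Hence $W_t$ is rational.

The curve $F_t=\{t+\re\alpha+\re\beta=0\}$ becomes over $\C$ an open subset of a
smooth curve of bidegree $(2,2)$ in $\PP^1\times\PP^1$, so it has genus one. The
functions $p=\re\alpha$ and $u=\im\alpha\cdot\im\beta$ map it onto the genus one
curve $u^2=(1-p^2)(1-(t+p)^2)$, whose $j$-invariant is a non-constant rational
function of $t$. By \S\ref{sec:basic} and Proposition~\ref{prop:reduction}, the
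$\V_3(\overline W_t)$ have altogether $\mathfrak c$ factors. We conclude by
Corollary~\ref{cor:count} with $Y=(\PP^1_\R)^{n-3}$.
\end{proof}

\section{Families of rational spheres of odd dimension}\label{sec:odd}

Let $n$ be odd and admissible. Let $r$ be the largest power of $2$ not exceeding
$n$, and put $s=n+2-r$. Since $n\ne 2r-1$, the integer $s$ is odd and
$3\le s\le r-1$. For $t\ge0$ we let
$W_t\subseteq\A^s\times\A^{r-1}=\A^{n+1}$ be the zero locus of
\begin{equation}\label{eq:odd}
f_t(x,y)=|y|^2+|x|^2+t^2|x|^4-x_1 .
\end{equation}
It is geometrically integral because $y$ has at least three coordinates. The
function $f_t$ is proper on $\R^{n+1}$, has positive definite Hessian, and takes
negative values. So $W_t(\R)$ is a regular level set, diffeomorphic to $\Sph^n$.
We put $X_t=\overline W_t$. For $t=0$ we get a round sphere.

\begin{proposition}\label{prop:oddrat}
The variety $X_t$ is rational.
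\end{proposition}

\begin{proof}
Setting $Y=(t|x|^2,y)$ identifies $W_t$ with the subvariety of $\A^s\times\A^r$
given by
\[
Y_1=t|x|^2,\qquad |Y|^2+|x|^2=x_1 .
\]
Lemma~\ref{lem:pfister} provides a similitude $T$ of ratio $q=|x|^2$ with
$Te_1=\tilde x$. We apply the transformation \eqref{eq:Phi}, use
\eqref{eq:rules}, and divide by $q$. The equations become
\[
\langle v,\tilde\mu\rangle=t,\qquad \mu_1=|v|^2+1 ,
\]
and have degree $1$ in $\mu$. They hold at $\mu=(2,t,0,\dots,0)$, $v=e_2$. At
this point their differentials in $\mu$ are $d\mu_2$ and $d\mu_1$, and their
gradients in $v$ are $2e_1+te_2$ and $-2e_2$. So Lemma~\ref{lem:rational}
applies.
\end{proof}

\begin{remark}
For $n=5$ this gives the following parametrisation of \eqref{eq:five} by
$v\in\R^4$ and $\mu_3\in\R$. Put $\mu_1=|v|^2+1$,
$\mu_2=(t-v_1\mu_1-v_3\mu_3)/v_2$ and $x=\mu/|\mu|^2$. Then $y$ is the imaginary
part of the quaternion $(x_1-x_2\qi-x_3\qj)(v_1+v_2\qi+v_3\qj+v_4\qk)$.
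\end{remark}

For $t>0$ let $E_t$ be the smooth projective model of the curve
\[
F_t=\{y_1^2=x_1-x_1^2-t^2x_1^4\}.
\]
The substitution $u=1/x_1$, $u'=y_1/x_1^2$ turns this equation into
$u'^2=u^3-u^2-t^2$. The cubic has discriminant $-(4t^2+27t^4)<0$. So $E_t$ is a
real elliptic curve with connected real locus, and
\begin{equation}\label{eq:j}
j(E_t)=-\frac{256}{4t^2+27t^4}.
\end{equation}

\begin{proposition}\label{prop:oddhodge}
For $t>0$, the Hodge structure $T_t=H_1(E_t(\C),\Q)$ is a non-trivial factor of
$\V_n(X_t)$. The $T_t$ form $\mathfrak c$ isomorphism classes.
\end{proposition}

\begin{proof}
The coordinates $x_2,\dots,x_s$ and $y_2,\dots,y_{r-1}$ can each be grouped in
pairs, and $f_t$ is invariant under the simultaneous rotation of these pairs.
Setting them to zero leaves the curve $F_t$. The first assertion thus follows
from Proposition~\ref{prop:reduction} and \S\ref{sec:basic}. The second holds
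because \eqref{eq:j} is an injective function of $t>0$.
\end{proof}

\section{Families of rational spheres of even dimension}\label{sec:even}

In even dimension the elliptic curves are replaced by K3 surfaces, and the
parametrisation requires four linear equations instead of two.

\subsection{Construction and rationality}

Let $n$ be even and admissible, so that $n\ge8$. We define integers $r,s,N$ as
follows.
\begin{itemize}
\item If $n\equiv0\pmod4$, we put $r=s=4$ and $N=n$.
\item If $n\equiv2\pmod4$, we let $r=N$ be the largest power of $2$ not exceeding
$n$, and put $s=n+4-r$. Since $n\neq2r-2$, we have $n\le 2r-6$, so $s\le r-2$.
\end{itemize}
In both cases $s$ is even, $N$ is a multiple of $r$ and of $4$, and
\[
4\le s\le r,\qquad s\le N-2,\qquad N\ge8,\qquad n=N+s-4 .
\]
On $\A^{n+1}$ we take coordinates $x=(x_1,\dots,x_s)$, $z=(z_2,\dots,z_s)$ and
$y=(y_1,\dots,y_{N-s-2})$. We write $x\cdot z=x_2z_2+\dots+x_sz_s$, and let $W_t$
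be the zero locus of
\begin{equation}\label{eq:even}
f_t(x,z,y)=|y|^2+|z|^2+|x|^2+t^2\bigl(|x|^4+(x\cdot z)^2\bigr)-x_1 .
\end{equation}
As a polynomial in $(y,z)$ over $\C(x)$, this has a quadratic part of rank at
least $3$, and the coefficients of $z_2^2$ and $z_3^2$ are coprime in $\C[x]$.
Hence $W_t$ is geometrically integral.

\begin{lemma}\label{lem:sphere}
For every real $t$, the set $W_t(\R)$ is a regular level set of $f_t$,
diffeomorphic to $\Sph^n$. The same holds, with $\Sph^2$ in place of $\Sph^n$,
for the restriction of $f_t$ to the coordinates $x_1,x_2,z_2$.
\end{lemma}

\begin{proof}
The function $f_t$ is proper, bounded below, and takes negative values. Its
derivative along $\sum y_i\partial_{y_i}+\sum z_i\partial_{z_i}$ is
$2(|y|^2+|z|^2+t^2(x\cdot z)^2)$. So at a critical point we have $y=z=0$, and $x$
is the unique critical point of the strictly convex function
$|x|^2+t^2|x|^4-x_1$. The Hessian of $f_t$ is positive definite there, because
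$f_t-t^2(x\cdot z)^2$ has positive definite Hessian and $x\cdot z$ vanishes at
this point. The only critical point of $f_t$ is thus a non-degenerate minimum,
with negative value. By the Morse lemma and the gradient flow, $f_t^{-1}(0)$ is
diffeomorphic to the standard sphere. The same proof applies to the restriction.
\end{proof}

We put $X_t=\overline W_t$.

\begin{proposition}\label{prop:evenrat}
The variety $X_t$ is rational.
\end{proposition}

\begin{proof}
Setting $Y=(0,\,z,\,t\,x\cdot z,\,t|x|^2,\,y)$ identifies $W_t$ with the
subvariety of $\A^s\times\A^N$ given by
\begin{equation}\label{eq:four}
Y_1=0,\qquad Y_{s+1}=t\langle Y,\tilde x\rangle,\qquad Y_{s+2}=t|x|^2,\qquad
|Y|^2+|x|^2=x_1 .
\end{equation}
Identify $\R^N$ with the left quaternionic vector space $\mathbb H^{N/4}$, and
let $\eps,\eps'$ be the first two vectors of its standard basis over $\mathbb H$.
Since $4\le s\le N-2$, there is a linear isometric embedding
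$\lambda\colon\R^s\to\R^N$ whose image is orthogonal to $\qi\eps$ and $\qj\eps$,
and such that
\[
\lambda e_1=\eps,\qquad \lambda e_2=\eps',\qquad \lambda e_3=\qi\eps',\qquad
\lambda e_4=\qj\eps'.
\]
The vectors $\lambda x$, $\qi\lambda x$, $\qj\lambda x$ are pairwise orthogonal,
of squared norm $q=|x|^2$, and their scalar products with $\eps$ are $x_1,0,0$.
So Lemma~\ref{lem:pfister} provides a similitude $T$ of ratio $q$ with
\[
Te_1=\lambda x,\qquad Te_{s+1}=\qi\lambda x,\qquad Te_{s+2}=\qj\lambda x,\qquad
T\tilde x=q\eps .
\]
We apply \eqref{eq:Phi}, use \eqref{eq:rules}, and divide by $q$. The equations
\eqref{eq:four} become
\[
\langle v,\lambda\mu\rangle=0,\qquad
\langle v,\qi\lambda\mu\rangle=t\langle v,\eps\rangle,\qquad
\langle v,\qj\lambda\mu\rangle=t,\qquad \mu_1=|v|^2+1 ,
\]
and have degree $1$ in $\mu$. They hold at $v=\eps'$,
$\mu=(2,0,0,-t,0,\dots,0)$, where $\lambda\mu=2\eps-t\qj\eps'$. At this point
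their differentials in $\mu$ are $d\mu_2$, $-d\mu_3$, $-d\mu_4$, $d\mu_1$. Their
gradients in $v$ are
\[
2\eps-t\qj\eps',\qquad (2\qi-t)\eps-t\qk\eps',\qquad 2\qj\eps+t\eps',\qquad
-2\eps',
\]
which are linearly independent over $\R$. So Lemma~\ref{lem:rational} applies.
\end{proof}

\subsection{A family of K3 surfaces}

Write $\rho=x_1^2+x_2^2$ and $h_t=x_1-\rho-t^2\rho^2$. Setting all coordinates
except $x_1,x_2,z_2$ to zero in $W_t$ gives the surface
\[
F_t=\bigl\{(1+t^2x_2^2)\,z_2^2=h_t\bigr\}\subseteq\A^3 .
\]
The function $u=(1+t^2x_2^2)z_2$ makes it birational to the double plane
$u^2=(1+t^2x_2^2)h_t$. We put $\omega_t=dx_1\wedge dx_2/u$.

\begin{lemma}\label{lem:K3}
For $t>0$, the surface $F_t$ is geometrically integral and birational to a K3
surface, on which $\omega_t$ is a nonzero holomorphic $2$-form. The same holds
over the field $\R(t)$, with $t$ an indeterminate.
\end{lemma}

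\begin{proof}
The branch curve of the double plane is the union of the two lines
$x_0^2+t^2x_2^2=0$ and of the quartic
$\Gamma=\{x_1x_0^3-\rho x_0^2-t^2\rho^2=0\}$. The points of $\Gamma$ at infinity
are the two points $x_0=\rho=0$. There $(x_0,\rho)$ are local coordinates, and
$\Gamma$ has ordinary cusps. At a singular point of $\Gamma$ in the affine plane
we would have $2x_1(1+2t^2\rho)=1$ and $x_2(1+2t^2\rho)=0$. Then $x_2=0$ and
$x_1$ would be a multiple root of $x_1-x_1^2-t^2x_1^4$, which is impossible since
$4t^2+27t^4\ne0$. The two lines meet each other, and meet the line at infinity,
only at $[x_0:x_1:x_2]=[0:1:0]$, which is not on $\Gamma$.

The branch curve is therefore a reduced sextic whose singular points all have
multiplicity $2$. So the double plane is geometrically integral, with du Val
singularities, and its minimal resolution is a K3 surface with holomorphic form
$\omega_t$. Finally $F_t$ has no other component, as $1+t^2x_2^2$ and $h_t$ are
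coprime.
\end{proof}

In particular $H_2(\overline F_t(\C),\Q)=T_t\oplus T'_t$, where $T_t$ is simple
with $h^{-2,0}=1$, and $T'_t$ is of type $(-1,-1)$. The form $\omega_t$ vanishes
on $T'_t$.

\begin{proposition}\label{prop:evenhodge}
For $t>0$, the Hodge structure $T_t$ is a non-trivial factor of $\V_n(X_t)$. The
$T_t$ form $\mathfrak c$ isomorphism classes.
\end{proposition}

\begin{proof}
Up to a factor $2$, the form $\omega_t$ is the Poincar\'e residue of the equation
of $F_t$. By Lemma~\ref{lem:sphere} it is a volume form on the sphere $F_t(\R)$,
including for $t=0$. These spheres form a smooth proper family, so
\[
p(t)=\Bigl|\int_{F_t(\R)}\omega_t\Bigr|
\]
is a positive continuous function on $[0,\infty)$. For $t>0$, the class
$[F_t(\R)]$ is thus not in $T_t'$, and $T_t$ is a factor of
$\V_2(\overline F_t)$. Group the coordinates in pairs
$(x_3,x_4),(x_5,x_6),\dots$, then $(z_3,z_4),(z_5,z_6),\dots$, and then
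$(y_1,y_2),(y_3,y_4),\dots$ The function $f_t$ is invariant under the
simultaneous rotation of these pairs. So Proposition~\ref{prop:reduction} shows
that $T_t$ is a factor of $\V_n(X_t)$.

For the second assertion consider, for $t>0$,
\[
a(t)=\int_{\overline F_t(\C)}\omega_t\wedge\overline{\omega}_t
=C\int_{\C^2}\frac{d\,\mathrm{vol}}{|(1+t^2x_2^2)\,h_t|},
\]
where $C>0$ is a constant. This number is finite and does not depend on the
birational model. The K3 surface over $\R(t)$ given by Lemma~\ref{lem:K3} spreads
out, together with its $2$-form, to a smooth projective family over a dense
Zariski open subset of the $t$-line. Hence $a$ is continuous on some interval
$(0,t_0)$. On the other hand $1/|x_1-\rho|$ is not integrable on $\C^2=\R^4$,
since it is bounded below by a positive multiple of $1/(1+\|x\|^2)$. By Fatou's
lemma, $a(t)\to\infty$ as $t\to0$. The function $\nu=p^2/a$ is therefore positive
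and continuous on $(0,t_0)$ and tends to $0$. It takes $\mathfrak c$ values.

Now let $T$ be a Hodge structure of weight $-2$ with $h^{-2,0}=1$, and let
$\omega$ span the $(2,0)$-part of $T^\vee\otimes\C$. Consider the numbers
\[
|\omega(\delta)|^2/S(\omega,\overline\omega),
\]
where $\delta\in T$ and $S$ is a rational bilinear form on $T^\vee$ with
$S(\omega,\overline\omega)\neq0$. They form a countable set that depends only on
the isomorphism class of $T$. For $T=T_t$ this set contains $\nu(t)$: take for
$\delta$ the component of $[F_t(\R)]$ in $T_t$, and for $S$ the cup product. As
$\nu$ takes $\mathfrak c$ values, the $T_t$ form $\mathfrak c$ isomorphism
classes.
\end{proof}

\subsection{Regular maps between the models}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:first}\,{\rm(1)} and~\ref{thm:second}\,{\rm(1)}]
Let $n$ be admissible. By Propositions~\ref{prop:oddrat} and~\ref{prop:evenrat},
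the $X_t$ are rational models of $\Sph^n$. By Propositions~\ref{prop:oddhodge}
and~\ref{prop:evenhodge}, each $\V_n(X_t)$ with $t>0$ has a non-trivial factor
$T_t$, and these factors form $\mathfrak c$ isomorphism classes.
Theorem~\ref{thm:first}(1) now follows from Corollary~\ref{cor:count}.

Let $J$ be given by Lemma~\ref{lem:free} for $V_t=\V_n(X_t)$. If $n$ is odd, we
first discard the countably many $t$ for which $E_t$ has complex multiplication.
Let $X$ be a model of $\Sph^n$. If there is a regular map $X(\R)\to X_t(\R)$ of
nonzero degree, then $T_t$ is a factor of $\V_n(X)$ by
Proposition~\ref{prop:functorial}. This is excluded for $X=Q_n$ by
\S\ref{sec:basic}, and for $X=X_{t'}$ when $t,t'$ are distinct elements of $J$. A
map of degree zero between $n$-spheres is null-homotopic, by Hopf's theorem.
\end{proof}

\begin{remark}
If $n$ is odd, the blow-up of $X_t$ at a real point is a rational model of
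$\R\PP^n$, and its real locus maps to $X_t(\R)$ with degree $\pm1$. Hence
$\R\PP^n$ also has continuum many rational models for every odd admissible $n$.
\end{remark}

\section{Birational homeomorphisms}\label{sec:homeo}

Let $X$ and $Y$ be smooth projective real varieties. A \emph{birational
homeomorphism} is a homeomorphism $X(\R)\to Y(\R)$ that agrees with a birational
map on a dense Zariski open subset. A \emph{piecewise isomorphism} is a bijection
$X(\R)\to Y(\R)$ for which $X(\R)$ has a finite partition into Zariski locally
closed subsets, each mapped biregularly onto a Zariski locally closed subset of
$Y(\R)$.

Every birational homeomorphism $\varphi$ is a piecewise isomorphism. Indeed, by a
result of Koll\'ar and Nowak \cite[Proposition 8]{KN}, a continuous rational
function on a smooth real variety is regular on each piece of some finite
partition into Zariski locally closed subsets. So there are such partitions
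$(P_i)$ of $X(\R)$ and $(P'_j)$ of $Y(\R)$ on whose pieces $\varphi$ and
$\varphi^{-1}$ are regular, and the sets $P_i\cap\varphi^{-1}(P'_j)$ form the
required partition.

Proposition~\ref{prop:functorial} does not apply to these maps. We use instead a
parity invariant, which requires integral coefficients.

\subsection{A motivic measure that ignores varieties without real points}

Fix a real elliptic curve $E$ such that $E(\R)$ is connected and
$\End(E_\C)=\Z$. Put $H=H^1(E(\C),\Z)$, and denote its cup product by $(\,,)$. We
write $\sigma$ for the action of complex conjugation on cohomology. As $E(\R)$ is
connected, $H$ has a basis of the form $e,\sigma e$. In particular
$(e,\sigma e)=\pm1$.

Let $A$ be a torsion-free integral Hodge structure of odd weight. After a Tate
twist we may assume that this weight is $1$. We let $m(A)$ be the rank modulo $2$
of the composition pairing
\[
\Hom(A,H)\times\Hom(H,A)\longrightarrow\End(H)=\Z ,
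\]
where $\Hom$ denotes morphisms of integral Hodge structures. The function $m$ is
additive on direct sums. It satisfies $m(A^\vee)=m(A)$, because $H$ is self-dual
up to twist. For a smooth projective complex variety $V$ we put
\[
m(V)=\sum_{k\text{ odd}}m\bigl(H^k(V(\C),\Z)/\mathrm{torsion}\bigr).
\]
By Bittner's theorem \cite[Theorem 3.1]{Bi}, the Grothendieck group
$K_0(\mathrm{Var}_\C)$ is generated by the smooth projective varieties, subject
to the relations $[\mathrm{Bl}_ZV]-[D]=[V]-[Z]$, where $Z$ is smooth and $D$ is
the exceptional divisor. The blow-up and projective bundle formulas hold for
integral Hodge structures, so $m$ respects these relations. It thus defines a
group homomorphism $m\colon K_0(\mathrm{Var}_\C)\to\Z$. (Ekedahl \cite{Ek} uses
Bittner's theorem in the same way to construct invariants of integral type.) Let
$\LL=[\A^1]$. From $m(V\times\PP^1)=2m(V)$ we get $m(\LL\gamma)=m(\gamma)$ for
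every class $\gamma$. In particular $m$ vanishes on polynomials in $\LL$.

\begin{proposition}\label{prop:even}
If $S$ is a quasi-projective scheme over $\R$ with $S(\R)=\emptyset$, then
$m(S_\C)$ is even.
\end{proposition}

\begin{proof}
By additivity, induction on the dimension and Lemma~\ref{lem:completion}, we may
assume that $S$ is smooth and projective of pure dimension $d$. By Poincar\'e
duality, $H^k$ and $H^{2d-k}$ contribute equally to $m(S_\C)$. It remains to show
that $m(A)$ is even when $d$ is odd and $A=H^d(S(\C),\Z)/\mathrm{torsion}$.

The cup product $(\,,)_A$ is unimodular and skew-symmetric, so taking adjoints
identifies $\Hom(A,H)$ with $M=\Hom(H,A)$. Hence $m(A)$ is the rank modulo $2$ of
the bilinear form $b$ on $M$ defined by
\[
(f\alpha,g\beta)_A=b(f,g)\,(\alpha,\beta)\qquad(\alpha,\beta\in H).
\]
On both $H$ and $A$, the involution $\sigma$ exchanges the Hodge types $(p,q)$
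and $(q,p)$. So $\tau(f)=\sigma f\sigma$ is an involution of $M$, and the form
$b'(f,g)=b(f,\tau g)$ has the same rank modulo $2$ as $b$. For $f\in M$ we have
\[
(fe,\sigma fe)_A=\bigl(fe,(\tau f)\sigma e\bigr)_A=\pm\,b'(f,f).
\]
The left-hand side is even, by Arnold's lemma \cite{Ar} for a free involution.
Explicitly, for any class $\alpha$, the reduction modulo $2$ of
$\alpha\cup\sigma\alpha$ is the restriction of an equivariant class, the norm of
$\alpha$. As $\sigma$ acts freely on $S(\C)$, it is pulled back from the quotient
manifold along a double cover, so it has degree zero modulo $2$.

Thus $b'$ is alternating modulo $2$, and its rank is even.
\end{proof}

\begin{corollary}\label{cor:piecewise}
Let $X$ and $Y$ be smooth projective real varieties. If $X(\R)$ and $Y(\R)$ are
piecewise isomorphic, then $m(X_\C)\equiv m(Y_\C)\pmod2$.
\end{corollary}

\begin{proof}
For a Zariski locally closed subset $P$ of a real locus, choose a locally closed
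subscheme $S$ with $S(\R)=P$ and put $\chi(P)=m(S_\C)\bmod2$. Two choices of $S$
differ by constructible sets without real points. So, by
Proposition~\ref{prop:even}, $\chi$ is well defined and additive on partitions. A
biregular isomorphism $P\to P'$ extends to an isomorphism between suitable
choices of $S$ and $S'$, and hence preserves $\chi$.
\end{proof}

\subsection{The spheres of odd dimension}

\begin{proof}[Proof of Theorem~\ref{thm:second}\,{\rm(2)}]
We use the notation of Section~\ref{sec:odd}, and first compute the class of
$W_{t,\C}$. Consider one of the $(n-1)/2$ pairs of coordinates from the proof of
Proposition~\ref{prop:oddhodge}. Over $\C$, the sum of their squares is a product
$\zeta\zeta'$ of two coordinates, and $f_t=g(b,\zeta\zeta')$, where $b$ stands
for the other coordinates. The map $(\zeta,\zeta')\mapsto\theta=\zeta\zeta'$ is a
trivial $\mathbb G_m$-bundle over $\theta\ne0$, and its fibre over $0$ has class
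$2\LL-1$. Hence
\[
[W_{t,\C}]=(\LL-1)\,[\{g(b,\theta)=0\}]+\LL\,[\{g(b,0)=0\}].
\]
The hypersurface $\{g(b,\theta)=0\}$ is an affine space. If the pair belongs to
$y$, the equation can be solved for $\theta$. If it belongs to $x$, we take
$|x|^2$ as a coordinate in place of $\theta$, and the equation can be solved for
$x_1$. The equation $g(b,0)=0$ is again of the form \eqref{eq:odd}, with two
fewer variables. By induction,
\[
[W_{t,\C}]=\LL^{(n-1)/2}\,[F_{t,\C}]+\text{a polynomial in }\LL .
\]
For $t>0$, the curve $F_{t,\C}$ is $E_{t,\C}$ with two points removed. The
schemes $W_t$ and $X_t$ share an open subset that contains all their real points.
By Proposition~\ref{prop:even} we obtain
\[
m(X_{t,\C})\equiv m\bigl(H^1(E_t(\C),\Z)\bigr)\pmod 2 .
\]

Now let $t\in J$ and take $E=E_t$. This is allowed, as $E_t(\R)$ is connected and
$E_t$ has no complex multiplication. Then $m(X_{t,\C})$ is odd. For
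$t'\in J\setminus\{t\}$, the curve $E_{t'}$ is not isogenous to $E_t$ over $\C$,
by the choice of $J$, and so $m(X_{t',\C})$ is even. Finally $m(Q_{n,\C})=0$,
because a quadric has no cohomology in odd degree. We conclude by
Corollary~\ref{cor:piecewise}.
\end{proof}

\begin{thebibliography}{BK01}

\bibitem[Ar]{Ar} V.~I. Arnold, \emph{Distribution of ovals of the real plane
algebraic curves, of involutions of four-dimensional smooth manifolds, and the
arithmetic of integer-valued quadratic forms}, Funct. Anal. Appl. \textbf{5}
(1971), 169--176.

\bibitem[Ba]{Ba} J. Banecki, \emph{Invariants of real affine varieties based on
their complexifications}, preprint (2026), arXiv:2605.22941.

\bibitem[BP]{BP} O. Benoist and A. Pirutka, \emph{On the rationality of some real
threefolds}, J. Inst. Math. Jussieu \textbf{25} (2026), 1555--1577.

\bibitem[BH]{BH} I. Biswas and J. Huisman, \emph{Rational real algebraic models
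of topological surfaces}, Doc. Math. \textbf{12} (2007), 549--567.

\bibitem[Bi]{Bi} F. Bittner, \emph{The universal Euler characteristic for
varieties of characteristic zero}, Compos. Math. \textbf{140} (2004), 1011--1032.

\bibitem[BK91]{BK91} J. Bochnak and W. Kucharz, \emph{Nonisomorphic algebraic
models of a smooth manifold}, Math. Ann. \textbf{290} (1991), 1--2.

\bibitem[BK01]{BK01} J. Bochnak and W. Kucharz, \emph{Complexification of real
algebraic varieties and vanishing of homology classes}, Bull. London Math. Soc.
\textbf{33} (2001), 32--40.

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Certaines
fibrations en surfaces quadriques r\'eelles}, preprint (2024).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{The Grothendieck group of algebraic stacks},
preprint (2009), arXiv:0903.3143.

\bibitem[HKT]{HKT} B. Hassett, J. Koll\'ar and Yu. Tschinkel, \emph{Rationality
of even-dimensional intersections of two real quadrics}, Comment. Math. Helv.
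\textbf{97} (2022), 183--207.

\bibitem[KN]{KN} J. Koll\'ar and K. Nowak, \emph{Continuous rational functions on
real and $p$-adic varieties}, Math. Z. \textbf{279} (2015), 85--97.

\bibitem[KP]{KP} A. Kuznetsov and Yu. Prokhorov, \emph{Rationality of Mukai
varieties over non-closed fields}, in: Rationality of varieties, Progr. Math.
\textbf{342}, Birkh\"auser, 2021; arXiv:2003.10761.

\bibitem[Lam]{Lam} T.~Y. Lam, \emph{Introduction to quadratic forms over fields},
Grad. Stud. Math. \textbf{67}, Amer. Math. Soc., 2005.

\bibitem[L\'az]{Laz} D. L\'az\'ar, \emph{On a problem in the theory of
aggregates}, Compositio Math. \textbf{3} (1936), 304.

\bibitem[Oz]{Oz} Y. Ozan, \emph{On homology of real algebraic varieties}, Proc.
Amer. Math. Soc. \textbf{129} (2001), 3167--3175.

\end{thebibliography}

\end{document}
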